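\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\renewcommand{\O}{\mathcal O}
\newcommand{\p}{\mathfrak p}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\fP}{\mathfrak P}
\newcommand{\cG}{\mathcal G}
\newcommand{\bH}{\mathbf H}
\newcommand{\sL}{\mathsf L}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\AJ}{\mathrm{AJ}}
\newcommand{\nb}{\mathrm{nb}}
\newcommand{\unr}{\mathrm{unr}}
\newcommand{\tr}{\mathrm{tr}}
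\newcommand{\sing}{\mathrm{sing}}
\newcommand{\rflx}{\mathrm{rflx}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\loc}{loc}

\begin{document}

\title{The order of the Selmer group and unitary Friedberg--Jacquet periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Corato-Zanarella showed that a nonzero Friedberg--Jacquet period on a definite unitary group $U_{2r}$ forces a rational Bloch--Kato Selmer group to vanish at admissible primes. Under two further conditions on the Galois image, we compute the exact length of the integral Selmer group from the period and its tame derivatives, and we extend the formula to Selmer groups of arbitrary corank. We deduce that twice the valuation of the period is at least the length of this Selmer group plus twice that of a twisted exterior square. We need neither ordinarity nor a second reciprocity law.
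\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main result}
Let $F/F^+$ be a CM extension with $F^+\ne\Q$ and quadratic character $\eta$, and write $\A$ for the finite ad\`eles of $F^+$. Let $V=V_1\oplus V_2$ be an orthogonal sum of totally positive definite hermitian spaces of rank $r\ge1$. Put $G=U(V)$ and $H=H_1\times H_2=U(V_1)\times U(V_2)$. We consider an automorphic representation of $G$ of weight $(0,\dots,0)$ whose base change $\Pi$ is cuspidal, and a strong coefficient field $E$ of $\Pi$. As in \cite[\S6.2.1]{CZ}, fix a finite set of places $\Sigma^+_{\min}\supseteq\Sigma^+_\Pi$ and a level $K=\prod K_v$. Outside $\Sigma^+_{\min}$ it is the stabilizer of a self-dual lattice, and its component at $\Sigma^+_{\min}$ is sufficiently small (neat and transferable).

Let $\lambda\mid\ell$ be a prime of $E$, let $\O$ be the ring of integers of $E_\lambda$, and put $k=\O/\lambda$. Let $T$ be a stable lattice in $\rho_{\Pi,\lambda}(r)$ and $\bar T=T/\lambda$. We write $\Sel(F,T)=H^1_f(F,T\otimes E_\lambda/\O)$, and similarly for other fields and lattices. Let $f\colon G(F^+)\backslash G(\A)/K\to\O$ be a nonzero eigenform with the Hecke eigenvalues of $\Pi$. Its Friedberg--Jacquet period is
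\[
\mathcal P(f)=\sum_{h\in H(F^+)\backslash H(\A)/(H(\A)\cap K)}f(h).
\]

The main theorem of Corato-Zanarella \cite[Theorems 1.1.2, 7.3.2]{CZ} says that $\Sel(F,T)$ is finite if $\mathcal P(f)\ne0$ and $\lambda$ is \emph{admissible}, that is, satisfies (L1)--(L6) of \cite[Definition 7.2.1]{CZ}. Peng \cite{Peng}, building on \cite{LTXZZ}, obtains finiteness from $L(\frac12,\Pi)\neq0$. Neither result gives the order of the group, which is what the Bloch--Kato conjecture goes on to predict. To study the order we use two more conditions, where $F_\rflx$ is the reflexive closure of $F$.
\begin{itemize}
\item[(L7)] Some element of $\Gamma_{F_\rflx(\mu_\ell)}$ acts on $\bar T$ as $-1$.
\item[(L8)] There is $\tau\in\Gamma_{F(\mu_{\ell^\infty})}$ with $T/(\tau-1)T\simeq\O$.
\end{itemize}

\begin{theorem}\label{A}
If $\lambda$ is admissible and satisfies \textup{(L7)}, then $\len_\O\Sel(F,T)\le2\ord_\lambda\mathcal P(f)$.
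\end{theorem}

The exact formula involves derivatives of the period. Call a place $v\notin\Sigma^+_{\min}$, $v\nmid\ell$, \emph{good} if the self-dual lattice at $v$ is the sum of its intersections with $V_{1,v}$ and $V_{2,v}$. Almost all places are good. If $v$ is good and split in $F$, choose $w\mid v$, a uniformizer $\varpi$, and a basis of the lattice adapted to the decomposition. Put $u_v=\left(\begin{smallmatrix}\varpi1_r&1_r\\0&1_r\end{smallmatrix}\right)\in\mathrm{GL}_{2r}(F_w)=G(F^+_v)$. For a finite set $Q$ of good split places, put
\[
u_Q=\prod_{v\in Q}u_v,\qquad Y_Q=H(F^+)\backslash H(\A)/(H(\A)\cap u_QKu_Q^{-1}).
\]
A homomorphism $\psi$ from $\Gamma_F$ to a finite abelian $\ell$-group is \emph{anticyclotomic} if complex conjugation $c$ inverts it. By class field theory and $z\mapsto z/z^c$, it is a character of $U_1(F^+)\backslash U_1(\A)$. We write $\psi(h)=\psi(\det h_1/\det h_2)$ for $h\in H(\A)$. If $\psi$ is unramified outside $Q$, this is a function on $Y_Q$.

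\begin{definition}\label{derived}
A good split place $v$, of norm $q_v$, is \emph{neutral} if $q_v\equiv1\bmod\ell$ and $\det(1-\Fr_w|\bar T)\ne0$. It is a \emph{Kolyvagin place of level $n$} if $q_v\equiv1\bmod\ell^n$ and $T/(\lambda^n,\Fr_w-1)T\simeq\O/\lambda^n$.

A \emph{datum of order $\nu$ and level $n$} consists of:
\begin{itemize}
\item a finite set $Q$ made of $\nu$ Kolyvagin places $v_1,\dots,v_\nu$ of level $n$ and some neutral places;
\item anticyclotomic $\psi_1,\dots,\psi_\nu\colon\Gamma_F\to\Z/\ell^n$, unramified outside $Q$, such that $\psi_i$ is totally ramified at $v_i$ and locally trivial at $v_j$ for $j\neq i$.
\end{itemize}
Its \emph{derived period} is
\[
\delta=\sum_{h\in Y_Q}\psi_1(h)\cdots\psi_\nu(h)f(hu_Q)\in\O/\lambda^n .
\]
Take the minimum of $\ord_\lambda\delta\in[0,n]$ over all data of order $\nu$ and level $n$. It is nondecreasing in $n$, and we denote its limit by $\partial^{(\nu)}\le\infty$. Put $\partial^{(\infty)}=\min_\nu\partial^{(\nu)}$.
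\end{definition}

We will see that $\partial^{(0)}=\ord_\lambda\mathcal P(f)$. Thus $\partial^{(\infty)}<\infty$ whenever $\mathcal P(f)\neq0$.

\begin{theorem}\label{B}
Let $\lambda$ be admissible and satisfy \textup{(L7)} and \textup{(L8)}, and suppose that $\partial^{(\infty)}<\infty$. Then $T$ extends to $\Gamma_{F^+}$ in two ways, $T^+$ and $T^-=T^+\otimes\eta$. Write
\[
\Sel(F^+,T^\pm)\simeq\bigoplus_{i\ge1}\lambda^{-e_i^\pm}\O/\O,\qquad\infty\ge e_1^\pm\ge e_2^\pm\ge\cdots\ge0,
\]
and let $\varrho^\pm$ be the coranks of these groups.
\begin{enumerate}
\item We have $\varrho^+\equiv\varrho^-\bmod2$, and $\partial^{(\nu)}=\infty$ for $\nu\not\equiv\varrho^\pm\bmod 2$.
\item For every $\nu\equiv\varrho^\pm\bmod2$,
\[
\sum_{i>\nu}(e_i^++e_i^-)=2\bigl(\partial^{(\nu)}-\partial^{(\infty)}\bigr).
\]
In particular, $\max(\varrho^+,\varrho^-)$ is the least $\nu$ with $\partial^{(\nu)}<\infty$.
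\item We have $\partial^{(\infty)}\ge\len_\O\Sel\bigl(F^+,(\wedge^2T^+)(-1)\otimes\eta\bigr)$.
\end{enumerate}
\end{theorem}

The case $\nu=0$ is the following sharpening of \cite[Theorem 1.1.2]{CZ}.

\begin{corollary}\label{C}
Let $\lambda$ be admissible and satisfy \textup{(L7)} and \textup{(L8)}. If $\mathcal P(f)\ne0$, then
\[
\len_\O\Sel(F,T)=2\ord_\lambda\mathcal P(f)-2\partial^{(\infty)},
\]
and consequently
\[
\len_\O\Sel(F,T)+2\len_\O\Sel\bigl(F^+,(\wedge^2T^+)(-1)\otimes\eta\bigr)\le2\ord_\lambda\mathcal P(f).
\]
\end{corollary}

\begin{remark}
We comment on the hypotheses and on what remains open.
\begin{enumerate}
\item Conditions (L7) and (L8) hold for almost all $\lambda$ in both families of examples of \cite[Remark 1.1.3(3)]{CZ}. For symmetric powers of a non-CM elliptic curve, this follows from Serre's open image theorem. If $\Pi$ is Steinberg at some place and $\lambda$ is admissible, a generator $\tau$ of tame inertia there satisfies (L8), by Lemma \ref{minimal}. For large $\ell$, Nori's theorem \cite{Nori} and the Jacobson--Morozov theorem then place $\tau$ in a subgroup $\mathrm{SL}_2(\mathbb F_\ell)$ of the residual image acting through $\mathrm{Sym}^{2r-1}$, which gives (L7).
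\item One may hope that Theorem \ref{B}(3) is an equality for a well chosen $f$. We do not prove this. For $r=1$ its right side is the length of the minus class group of $F$ tensored with $\O$, which enters the period through the centre of $G$. Equality is then essentially the $\lambda$-part of the Birch--Swinnerton-Dyer formula.
\item Formulas shaped like Theorem \ref{B}(2) go back to Kolyvagin \cite{Kol}, Mazur--Rubin \cite{MR} and Kurihara \cite{Kur}. For toric periods, the case $r=1$, see \cite{BD,How,Kim}.
\end{enumerate}
\end{remark}

\subsection{Strategy and new obstacles}
The method of \cite{BD,How,LTX} for bounding lengths alternates between two reciprocity laws. For Friedberg--Jacquet periods, \cite{CZ} supplies the first and leaves the second open. We use only the first. By twisting it, we show that every anticyclotomic twist of the period annihilates the correspondingly twisted Selmer group. Two obstacles remain.
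\begin{enumerate}
\item An annihilator bounds only the exponent of a group. We therefore deform $T$ by characters ramified at auxiliary places. In the limit we get a power series ring $\Lambda$, a square matrix $\Phi$ computing the Selmer group, and a period $\theta\in\Lambda$ which kills $\coker\Phi$ in codimension one. We choose the places so that $\coker\Phi$ needs at most two generators at each prime of height one. Then $\det\Phi$ divides $\theta^2$. The valuation of the quotient at the origin turns out to be independent of all choices, and this gives the exact formula.
\item The choice of places rests on the derivatives of $\Phi$, which are height pairings of the kind introduced by Mazur and Tate \cite{MT}. Since $T\simeq T^c$, they are degenerate at the trivial character. We compute them instead at the generic point of a divisor, where the character differs from its inverse.
\end{enumerate}
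The limit process is that of Taylor and Wiles. It was applied to Selmer groups by Sweeting \cite{Swe} and to $L$-values by Kriz and Nordentoft \cite{KN}; see also \cite{HIT}. Kurihara \cite{Kur} passes from annihilation to Fitting ideals by a different route, using Euler systems of Gauss sum type. The idea behind Theorem \ref{B}(3), that a period detecting a functorial image is divisible by a relative congruence number, appears in Tilouine--Urban \cite{TU}.

\subsection{Outline of this article}
Section \ref{S2} proves norm relations at split places, and Section \ref{S3} sets up the Selmer complexes. Section \ref{S4} twists the reciprocity law of \cite{CZ}; it is the only section that uses geometry. Section \ref{S5} proves the divisibility in families. Section \ref{S6} deduces the main theorems.

\subsection{Conventions and notations}
\begin{itemize}
\item From now on $\lambda$ is admissible and satisfies (L7). In particular $\ell\ge4r+2$ is unramified in $F$, and $\bar T$ is absolutely irreducible. We let $\Sigma$ be the set of places of $F$ above $\Sigma^+_{\min}$ or $\ell$.
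\item The cyclotomic character $\epsilon_\ell$ has Hodge--Tate weight $1$, and $\Fr_w$ is an arithmetic Frobenius. We put $g^c=cgc$, and $N^c$ denotes a module $N$ with $g$ acting through $g^c$. We write $a\sim b$ for equality up to a unit.
\item There is a perfect pairing $\langle\,,\rangle\colon T\times T^c\to\O(1)$. It is symmetric by \cite[Theorem 1.2]{BC}.
\item We take (L4-2) in the following form. There is $\gamma\in\Gamma_{F^+_\rflx}\setminus\Gamma_F$, with $\xi=\epsilon_\ell(\gamma)\not\equiv\pm1\bmod\ell$, such that $\gamma^2$ has $1$ as a simple eigenvalue on $\bar T$ and does not have the eigenvalue $-\xi$. (The excluded eigenvalue is printed as $-1$ in \cite{CZ}, but it is $-\xi$ that yields condition (P5) there.)
\end{itemize}

\section{Computation on spherical functions}\label{S2}
\subsection{Norm relations}
Let $A$ be an $\O$-algebra, and let $\chi\colon\Gamma_F\to A^\times$ be anticyclotomic and unramified outside a finite set $Q$ of good split places. Define the twisted period
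\[
\theta_Q(\chi)=\sum_{h\in Y_Q}\chi(h)f(hu_Q)\in A .
\]
Let $v\notin Q$ be good and split, put $q=q_v$, and let $X$ be the value of $\chi$ at $\varpi\in F_w^\times=U_1(F_v^+)$. We view $G(F_v^+)/K_v$ as the set of lattices in $V_w$. For $0\le j\le2r$, let $a_j$ be the eigenvalue on $f$ of the operator summing over the $\sL'$ with $\varpi\sL\subseteq\sL'\subseteq\sL$ of colength $j$ in $\sL$. Finer relations than (2) below are proved in \cite{GS}; we give a direct proof of what we need.

\begin{lemma}\label{norm}
\begin{enumerate}
\item We have $(a_j-a_{2r-j})\theta_Q(\chi)=0$ for all $j$.
\item We have $\theta_{Q\cup\{v\}}(\chi)=e_v\theta_Q(\chi)$, where $e_v\equiv(-X)^{-r}\sum_ja_j(-X)^j\bmod(q-1)A$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a lattice $\sL$ and $s=1,2$, let $\sL_s$ be its intersection with $V_{s,w}$ and $\sL^s$ its projection to $V_{s,w}$. Then $\sL^1/\sL_1\simeq\sL^2/\sL_2$. Say that $\sL$ has type $i$ if this module is killed by $\varpi$ and has length $i$. The lattices of type $i$ form one $H(F_v^+)$-orbit. The standard lattice has type $0$. Its image under $u_v$ consists of the integral pairs $(x,y)$ with $x\equiv y\bmod\varpi$, and has type $r$.

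Let $\phi_i(\sL)=X^{l(\sL_1)-l(\sL_2)}$ if $\sL$ has type $i$, and $\phi_i(\sL)=0$ otherwise; here $l$ is the colength relative to the standard lattice. Away from $v$, let $\phi^v$ be supported on $H(\A^v)u_QK^v$, with $\phi^v(hu_Q)=\chi(h)$. Put
\[
S_i=\sum_{g\in H(F^+)\backslash G(\A)/K}(\phi_i\otimes\phi^v)(g)f(g),
\]
so that $S_0=\theta_Q(\chi)$ and $S_r=\theta_{Q\cup\{v\}}(\chi)$.

A lattice $\mathsf M=\mathsf M_1\oplus\mathsf M_2$ of type $0$ satisfies $\varpi\mathsf M\subseteq\sL\subseteq\mathsf M$ exactly when $\sL^s\subseteq\mathsf M_s\subseteq\varpi^{-1}\sL_s$ for $s=1,2$. This forces $\sL$ to have some type $i$, and then $\varpi^{-1}\sL_s/\sL^s$ has dimension $r-i$. If $a,b$ are the lengths of $\mathsf M_1/\sL^1$ and $\mathsf M_2/\sL^2$, then $\mathsf M/\sL$ has length $a+b+i$ and $\phi_0(\mathsf M)=X^{b-a}\phi_i(\sL)$. Hence
\begin{equation}\label{hecke}
a_jS_0=\sum_{a+b+i=j}\binom{r-i}{a}_q\binom{r-i}{b}_qX^{b-a}S_i .
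\end{equation}
The substitution $(a,b)\mapsto(r-i-b,r-i-a)$ gives (1).

The equations with $j\le r$ are unitriangular, so every $S_i$ lies in $AS_0$. Multiply \eqref{hecke} by $(-X)^j$ and sum over $j$. The coefficient of $S_r$ is $(-X)^r$. For $i<r$, the coefficient of $S_i$ has the factor $\sum_a(-1)^a\binom{r-i}a_q$, which is divisible by $q-1$. This gives (2).
\end{proof}

\subsection{Self-duality}\label{selfdual}
The number $a_j$ is $q^{j(2r-j)/2}$ times the $j$-th elementary symmetric function of the Satake parameters. Suppose that $\theta_Q(\chi)\neq0$ for some $Q$ and some $\overline{\Q}_\ell$-valued $\chi$. By Lemma \ref{norm}(1), at almost all split places the Satake parameters are stable under inversion and have product $1$. By Chebotarev's theorem,
\begin{equation}\label{sd}
\Pi\simeq\Pi^\vee,\qquad T\simeq T^*(1)\simeq T^c,\qquad\det T=\epsilon_\ell^r .
\end{equation}
If there is no such $\chi$, then $\mathcal P(f)$ and all derived periods vanish, and our theorems are empty. \emph{We assume \eqref{sd} from now on.}

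Modulo $q-1$, we now have $\sum_ja_j(-X)^j\equiv\det(1-X\Fr_w|T)$, and replacing $X$ by $X^{-1}$ changes this by a unit. Suppose that $A$ is local with residue field $k$. Then
\begin{equation}\label{ev}
e_v\in A^\times\ \text{ if $v$ is neutral},\qquad e_v\sim P_v:=\det(1-\chi(\Fr_w)\Fr_w|T)\ \text{ if $q_v=1$ in $A$}.
\end{equation}
In particular $\partial^{(0)}=\ord_\lambda\mathcal P(f)$.

\section{Preliminaries on Galois cohomology}\label{S3}
\subsection{Auxiliary characters}\label{iota}
Let $L_0$ be the extension of $F_\rflx(\mu_\ell)$ cut out by $\bar T$, and let $\Omega$ be its maximal pro-$\ell$ extension. Condition (L7) gives a central involution of $\Gal(L_0/F^+)$. A Sylow $2$-subgroup of $\Gal(\Omega/F^+)$ containing $c$ maps isomorphically to a Sylow $2$-subgroup of $\Gal(L_0/F^+)$. So our involution lifts to an involution $\iota\in\Gal(\Omega/F)$ commuting with $c$. It acts as $-1$ on $T$, and trivially on $F_\rflx$ and on every Galois $\ell$-extension of $F(\mu_\ell)$.

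We will often use the following consequence of Sah's lemma. Let $L\subseteq\Omega$ be Galois over $F$, with $\iota$ central in $\Gal(L/F)$. If $\iota$ acts as $-1$ on a finite $\O[\Gal(L/F)]$-module $N$, then
\begin{equation}\label{sah}
H^1(F,N)\to\Hom(\Gamma_L,N)\quad\text{is injective}.
\end{equation}

Let $S\supseteq\Sigma$ be a finite $c$-stable set of finite places. Let $F_{S,n}$ be the Kummer extension of $F(\mu_{\ell^n})$ defined by the finite group $H^1(\Gamma_{F,S},\mu_{\ell^n})$.

\begin{lemma}\label{chars}
\begin{enumerate}
\item Let $w\notin S$ be split over $F^+$ and split completely in $F_{S,n}$. There is an anticyclotomic $\psi\colon\Gamma_F\to\Z/\ell^n$ which is totally ramified at $w$, unramified outside $\{w,w^c\}$, and locally trivial on $S$.
\item Let $w_i\in S$ lie above distinct split places of $F^+$, and prescribe homomorphisms $\Gamma_{F_{w_i}}\to\Z/\ell^n$. They are the local components of an anticyclotomic $\psi$ which is unramified outside the $w_i,w_i^c$ and one neutral place not below $S$.
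\end{enumerate}
\end{lemma}
\begin{proof}
Take local homomorphisms to $\Z/\ell^n$ at the places of $S$, trivial where nothing is prescribed. Take also a surjection $I_w\to\Z/\ell^n$ at a place $w\notin S$ split in $F(\mu_{\ell^n})$. By Poitou--Tate duality, these come from a character $\psi'$ of $\Gamma_{F,S\cup\{w\}}$ exactly when the sum of the functionals they define on $H^1(\Gamma_{F,S},\mu_{\ell^n})$ is zero. As $\ell$ is odd, Kummer theory identifies such functionals with elements of $\Gal(F_{S,n}/F(\mu_{\ell^n}))$. For a suitable surjection, the functional at $w$ is $\Fr_w$. So the condition is that $\Fr_w$ equal a certain element $\sigma$ of this group, and $\sigma=1$ in case (1).

In case (2), lift $\sigma$ to a pro-$\ell$ element of $\Gal(\Omega/F)$, and choose $w$ above a good split place with Frobenius close to $\iota\sigma$. All eigenvalues of $\Fr_w$ on $\bar T$ are $-1$, so the place is neutral. In both cases take $\psi=\psi'-\psi'^c$.
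\end{proof}

\subsection{Local conditions}
The rigidity condition (L5) includes the requirement that, at places of $\Sigma^+_{\min}$, every lifting of the residual representation is minimally ramified. This means in particular that tame inertia keeps its Jordan type on the invariants of the prime-to-$\ell$ part of inertia \cite[\S3.4]{LTXZZ2}. So the inertia coinvariants of such a lifting in characteristic zero have dimension $\dim_k\bar T_{I_w}$.

\begin{lemma}\label{minimal}
Let $\bH$ be an $\O[\Gamma_F]$-lattice which over $\overline\Q_\ell$ is a direct sum of representations $\rho_{\Pi'}(r)$, with $\Pi'$ relevant in the sense of \cite[Definition 6.1.2]{CZ} and with reduction $\bar T$. Let $w\nmid\ell$, and assume that $w\in\Sigma$ or that $\bH$ is unramified at $w$. Then $\bH_{I_w}$ is torsion free. Moreover, for $F'/F_w$ finite unramified, every class in $H^1(F',\bH)$ is unramified.
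\end{lemma}
\begin{proof}
Suppose that $w\in\Sigma$ and that there are $b$ summands. Then $\bH_{I_w}$ has rank $b\dim\bar T_{I_w}$. Its reduction has at most this dimension, since $\bH/\lambda$ has $b$ Jordan--H\"older factors, all equal to $\bar T$. So in all cases $H^1(I_w,\bH)\simeq\bH_{I_w}(-1)$ is torsion free. On the other hand, $H^1(F',\bH)$ is torsion, because each $\rho_{\Pi'}(r)$ is pure of weight $-1$ at $w$ \cite[Proposition 6.1.4]{CZ}.
\end{proof}

A \emph{twist} is a triple $(A,\chi,Q)$ as in Section \ref{S2}, with $A$ a finite local ring with residue field $k$. For a finite $A$-module $M$, put $T_M=T\otimes_\O M(\chi)$. For $w\nmid\ell$, let $H^1_f(F_w,T_M)$ be the unramified subgroup. For $w\mid\ell$, let it be the group of extensions which are torsion crystalline with weights in $[1-r,r]$.

We use the following facts from Fontaine--Laffaille theory; see \cite[\S4]{BK}, \cite[\S6]{Niz} and \cite[\S7.1]{CZ}. For $w\mid\ell$,
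\begin{equation}\label{FL}
\len H^1_f(F_w,T_M)-\len H^0(F_w,T_M)=r[F_w:\Q_\ell]\len M .
\end{equation}
The conditions for a module and its Cartier dual are exact annihilators. A map from a crystalline lattice with weights in $[1-r,r]$ respects $H^1_f$, and $H^1_f(F_w,T)\to H^1_f(F_w,T/\lambda^n)$ is onto. Orthogonality for pairings with values in $M(1)$ follows by composing with the characters of $M$.

\subsection{Selmer complexes}
Let $Z^1_f$ denote the cocycles with class in $H^1_f$. For $w\in\Sigma$, put $U_w(M)=[T_M\to Z^1_f(F_w,T_M)]$ in degrees $0,1$. Following Nekov\'a\v r \cite{Nek}, define
\[
C_Q(M)=\mathrm{Cone}\Bigl(C^\bullet(\Gamma_{F,\Sigma\cup Q},T_M)\oplus\bigoplus_{w\in\Sigma}U_w(M)\to\bigoplus_{w\in\Sigma}C^\bullet(F_w,T_M)\Bigr)[-1].
\]
Then $H^1(C_Q(M))$ is the group of classes in $H^1(F,T_M)$ that lie in $H^1_f$ at all $w\nmid Q$.

\begin{lemma}\label{complex}
\begin{enumerate}
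\item Let $d=\dim_kH^1(C_Q(k))$. There is a $d\times d$ matrix $\Phi$ over $A$ such that $C_Q(M)$ is homotopy equivalent, functorially in $M$, to $[M^d\xrightarrow{\Phi}M^d]$ in degrees $1,2$. It is unique up to changes of bases, and compatible with base change in $A$.
\item The map $H^2(C_Q(M))\to\bigoplus_{w\mid Q}H^2(F_w,T_M)$ is surjective.
\item Adding a neutral place to $Q$ does not change $\Phi$. Adding a good split place $v$ with $q_v=1$ in $A$ increases $d$ by at most $4r$, and multiplies $\det\Phi$ by $P_v^2$ up to a unit.
\end{enumerate}
\end{lemma}
\begin{proof}
The functor $M\mapsto Z^1_f(F_w,T_M)$ is left exact. For $w\mid\ell$, this is because submodules of torsion crystalline modules are torsion crystalline. For $w\nmid\ell$, it is because $T_M^{I_w}=T^{I_w}\otimes M$ is exact in $M$, by Lemma \ref{minimal}. The length of $Z^1_f$ is additive in $M$, by \eqref{FL} and its analogue with right side $0$ for $w\nmid\ell$. So the functor is exact. Hence $C_Q(M)=C_Q(A)\otimes_AM$, and $C_Q(A)$ is a complex of flat, hence free, modules over the Artinian ring $A$. Such a complex is homotopy equivalent to a minimal one, unique up to isomorphism, whose ranks are the dimensions of the $H^i(C_Q(k))$.

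Since $\bar T$ and $\bar T^*(1)$ have no invariants, $H^0$ vanishes, and Poitou--Tate duality shows that
\[
H^2(\Gamma_{F,\Sigma\cup Q},T_M)\to\bigoplus_{w\in\Sigma\text{ or }w\mid Q}H^2(F_w,T_M)
\]
is onto. This gives (2) and the vanishing of $H^i$ for $i\ge3$. By Tate's formulas and \eqref{FL}, the Euler characteristic of $C_Q(k)$ is $(-2r-2r+4r)[F^+:\Q]=0$. This proves (1).

For (3), the cone of $C_Q(A)\to C_{Q\cup\{v\}}(A)$ is the sum over $w\mid v$ of the complexes $[T_A(-1)\xrightarrow{\Fr_w-1}T_A(-1)]$ in degrees $1,2$. They are acyclic if $v$ is neutral. If $q_v=1$ in $A$, both have determinant $\sim P_v$, since $T_A^c\simeq T_A^*(1)$.
\end{proof}

\section{Twisted first explicit reciprocity law}\label{S4}
\subsection{Set-up}
Let $\cG=\Gal(F'/F)$ be a finite anticyclotomic $\ell$-group, unramified outside a set $Q$ of good split places, and let $\chi\colon\Gamma_F\to\O[\cG]^\times$ be the tautological character. Fix $m\ge1$. A \emph{level raising prime} is a special inert prime $\p\mid p$ of $F^+$ satisfying (P1)--(P6) of \cite[\S6.2.1]{CZ}, such that all places above $p$ are good and outside $Q$. By (P4), the modules $H^1_\unr(F_\p,T/\lambda^m)$ and $H^1_\sing(F_\p,T/\lambda^m)$ are free of rank one over $\O/\lambda^m$, and they are dual to each other. We write $\sing_\p$ for the projection to $H^1_\sing$. Note that $\chi$ is locally trivial at $\p$.

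Let $V^\nb=V_1^\nb\oplus V_2$ be the standard indefinite space nearby to $V$ at $\p$. Let $\Sh^\nb$ be its Shimura variety, of level $K$ away from $\p$ and of almost self-dual level at $\p$. Put $\Sh=G(F^+)\backslash G(\A)/K$. Let $\m\supseteq\n$ be the Hecke ideals of $\Pi$ modulo $\lambda$ and $\lambda^m$. The product of $\Sh^\nb_{F_\p}$ with an auxiliary finite \'etale scheme $\mathcal T$ has a semistable model $\mathcal M$. All our constructions are constant along $\mathcal T$, and we omit it. For $?\in\{\circ,\bullet\}$ there are the basic correspondences $S^?\leftarrow B^?\to\mathcal M$. Here $S^?$ is a Shimura set of $G$, with $S^\circ=\Sh$, and $B^?\to S^?$ has geometrically connected fibres \cite[\S4.2]{CZ}. We use three results of \cite{CZ}.

\begin{itemize}
\item[(R1)] (\cite[Remark 6.2.2, Theorems 2.3.2, 6.2.4, 6.2.6, Definition 6.2.7]{CZ}.) The $\m$-localized cohomology of $\Sh^\nb_{\overline F}$ is concentrated in degree $2r-1$. The module $\bH=H^{2r-1}(\Sh^\nb_{\overline F},\O(r))_\m$ is free, and $\bH/\n$ is a direct sum of copies of $T/\lambda^m$. There is an isomorphism $\varphi_{\mathrm{lr}}\colon H^1_\sing(F_\p,\bH/\n)\to\O[\Sh]/\n$ such that, whenever a $K$-theory class $\mathcal Z$ on $\mathcal M$ extends a codimension $r$ cycle $Z$ on $\Sh^\nb_{F_\p}$,
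\[
\varphi_{\mathrm{lr}}(\sing_\p\AJ(Z))=\nabla\mathcal Z,\qquad\nabla=I^\circ\,\mathrm{inc}^*_\circ+(p+1)T^{\circ\bullet}\,\mathrm{inc}^*_\bullet .
\]
Here $\mathrm{inc}_?^*$ takes degrees on the fibres of $B^?\to S^?$, and $I^\circ,T^{\circ\bullet}$ are Hecke operators at $\p$.

\item[(R2)] (\cite[Propositions 4.3.14, 4.3.17]{CZ}, and the formula for individual Kudla--Rapoport cycles in the proof of \cite[Theorem 6.3.5]{CZ}.) Let $K_1^p$ be any neat level, $g\in G(\A^p)$, and $\sL\subset V_2\otimes\Q_p$ a lattice. The associated derived Kudla--Rapoport cycle $\mathcal Z(\sL,g)$ at level $K_1^p$ extends a cycle defined over $F$, and
\[
(\nabla\mathcal Z(\sL,g))(x)=\sum_{\gamma\in H_1(F^+)\backslash G(F^+)}\bigl(\nabla_\sL\otimes\mathbf 1[H_1(\A^p)gK_1^p]\bigr)(\gamma x).
\]
The factor of $\nabla_\sL$ at $\p$ is the total intersection $\nabla_{\sL_\p}$ of \cite[Theorem 3.4.15]{CZ}. Its factor at any other $\mathfrak q\mid p$ is the indicator function of the self-dual lattices containing $\sL_{\mathfrak q}$.

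\item[(R3)] (\cite[Corollary 5.3.6, Theorem 5.3.8]{CZ}, as combined in the proof of \cite[Theorem 6.3.7]{CZ}.) For an $H_2(F_\p^+)$-orbit $e$ of integral lattices in $V_{2,\p}$, put $\phi_e^\circ=\sum_{\sL_\p\in e}\nabla_{\sL_\p}$. There are spherical Hecke operators $T_e$ and $T'$ at $\p$ over $\O$, with almost all $T_e$ zero, such that
\[
\sum_eT_e*\phi_e^\circ=T'*\mathbf 1[H(F_\p^+)K_\p],
\]
and such that the eigenvalue of $T'$ on $f$ is a unit.
\end{itemize}
Moreover, $\bH$ is a lattice of the kind considered in Lemma \ref{minimal}; see \cite[\S3.2, \S6.4]{LTXZZ}. It is unramified outside $\Sigma\cup\{\p\}$ and crystalline above $\ell$.

\subsection{Twisting the cycles}
\begin{theorem}\label{rec}
For every level raising prime $\p$ there is a class $\kappa\in H^1(F,T/\lambda^m\otimes\O[\cG](\chi^{-1}))$ which lies in $H^1_f$ outside $Q\cup\{\p\}$, and such that $\sing_\p\kappa$ is $\theta_Q(\chi)$ times a generator.
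\end{theorem}
\begin{proof}
\emph{Step 1: a locally constant function.} Let $K_1$ be the kernel of $\chi\circ\det$ on $K$. It differs from $K$ only at $Q$. At level $K_1$, the character $\chi\circ\det$ defines a $\cG$-valued function $D$ on the set of geometric components of the Shimura variety. By the reciprocity law for components, $\Gamma_F$ acts on $D$ through $\chi^{\pm1}$. So $D$ is defined over $F_\p$, and it extends to a locally constant function on the regular model $\mathcal M_1$ of level $K_1$.

The pullback of $D$ to $B^?$ descends to a function $D^?$ on the Shimura set. In the prime-to-$p$ tower, translation by $g\in G(\A^p)$ multiplies $D$, and hence $D^?$, by $\chi(\det g)$. By weak approximation, $G(\A^p)$ is transitive on the tower of Shimura sets. Therefore $D^?=c^?\cdot\chi\circ\det$ for some $c^?\in\cG$. The fibres of $B^\circ$ and $B^\bullet$ attached to incident lattices meet in $\mathcal M_1$ \cite[\S5.5]{LTXZZ}, so $c^\circ=c^\bullet$. We rescale $D$ to make both equal to $1$.

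Hecke operators at $\p$ commute with multiplication by $\chi\circ\det$. The correspondences at level $K_1$ are pulled back along the finite \'etale map $\mathrm{pr}\colon\mathcal M_1\to\mathcal M$. Consequently
\begin{equation}\label{twist}
\nabla\,\mathrm{pr}_*\bigl(D\cdot\mathcal Z(\sL,g)\bigr)=\mathrm{pr}_*\bigl((\chi\circ\det)\cdot\nabla\mathcal Z(\sL,g)\bigr).
\end{equation}

\emph{Step 2: obtaining the period.} Let $\mathcal C$ be the $\O[\cG]$-module spanned by the generic fibres of the classes $\mathrm{pr}_*(D\cdot\mathcal Z(\sL,g))$. Since $\Pi$ is self-dual, pairing with $f$ defines a map $\O[\Sh]/\n\to\O/\lambda^m$. For $Z\in\mathcal C$, pair $\varphi_{\mathrm{lr}}(\sing_\p\AJ(Z))$ with $f$. The values obtained form an ideal $J\subseteq\O[\cG]/\lambda^m$. We claim that $\theta_Q(\chi)\in J$.

Let $\phi^\p$ be the function on $G(\A^\p)/K^\p$ supported on the $H(\A^\p)$-orbit of $u_Q$, with $\phi^\p(hu_Q)=\chi(h)$. Let $O$ be the $H_1(\A^\p)$-orbit of $h_2u_Q$, where $h_2\in H_2(\A^\p)$. The character $\chi\circ\det$ is trivial on $H_1(\A)\cap u_QKu_Q^{-1}$. So the orbit of $h_2u_Q$ at level $K_1$ maps bijectively to $O$, and on it $\chi\circ\det$ is a constant unit times $\phi^\p$. At $\mathfrak q\mid p$, $\mathfrak q\ne\p$, the orbit $O$ consists of the self-dual lattices containing a given self-dual lattice of $V_{2,\mathfrak q}$. Thus (R1), (R2) and \eqref{twist} give, for every $\sL_\p$,
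\begin{equation}\label{kudla}
\sum_{x\in H_1(F^+)\backslash G(\A)/K}(\nabla_{\sL_\p}\otimes\phi^\p\mathbf 1[O])(x)f(x)\in J .
\end{equation}
The group $H_2(\A)$ acts transitively on the pairs $(\sL_\p,O)$ with $\sL_\p\in e$, with neat open compact stabilizers. So $H_2(F^+)$ acts freely, with finitely many orbits. Summing \eqref{kudla} over representatives gives
\[
\sum_{x\in H(F^+)\backslash G(\A)/K}(\phi_e^\circ\otimes\phi^\p)(x)f(x)\in J .
\]
Multiply by the eigenvalue of $T_e$ on $f$ and sum over $e$. By (R3), the result is a unit times $\theta_Q(\chi)$. This proves the claim.

\emph{Step 3: the class.} Choose $Z\in\mathcal C$ giving the value $\theta_Q(\chi)$. Its coefficients are cycles over $F'$, permuted by $\cG$ through translation. By Shapiro's lemma, $\AJ(Z)$ descends to $H^1(F,\bH\otimes\O[\cG](\chi^{\pm1}))$. This class is unramified at the places $w\nmid\ell$ outside $Q\cup\{\p\}$, by Lemma \ref{minimal}. It is crystalline above $\ell$, by \cite[Proposition 7.1.5]{CZ}.

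Since $\bH/\n$ is a sum of copies of $T/\lambda^m$, every functional on $H^1_\sing(F_\p,\bH/\n)$ is induced by a Galois map $\bH/\n\to T/\lambda^m$. Push the class forward by the map inducing $\varphi_{\mathrm{lr}}$ followed by pairing with $f$. If the character obtained is $\chi$ rather than $\chi^{-1}$, conjugate the class by $c$ and use $T^c\simeq T$.
\end{proof}

\subsection{Annihilation}
\begin{proposition}\label{ann}
Let $(A,\chi,Q)$ be a twist and $M$ a finite $A$-module. Then $\theta_Q(\chi)$ kills every $s\in H^1(C_Q(M))$ which is locally trivial above $Q$.
\end{proposition}
\begin{proof}
Take $\cG$ to be the image of $\chi$, and $m$ with $\lambda^mA=0$. For a level raising prime $\p$, the local invariants of $s\cup\kappa\in H^2(F,M(1))$ vanish away from $\p$. So the invariant at $\p$ vanishes too. This says that $\theta_Q(\chi)s$ has zero image in $H^1_\unr(F_\p,T_M)\simeq M$.

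Suppose that $\theta_Q(\chi)s\neq0$. Some nonzero multiple of it is killed by the maximal ideal $\m_A$. As $H^1(F,T_M)$ is left exact in $M$, this multiple lies in $H^1(F,\bar T)\otimes_kM[\m_A]$. We obtain a nonzero $\bar s\in H^1(F,\bar T)$ which is locally trivial at every level raising prime. We show that this is impossible.

Let $L$ be the extension of $F_\rflx(\mu_{\ell^m})$ cut out by $T/\lambda^m$. Take $\gamma$ as in (L4-2), and replace it by its prime-to-$\ell$ part. Then the eigenvalue $1$ of $\gamma^2$ lifts to $T$. Let $e\colon\bar T\to\bar T/(\gamma^2-1)\bar T\simeq k$ be the projection, and choose a lift of $\iota$ to $\Gamma_F$. Let $\gamma'\in\Gamma_L\gamma\cup\Gamma_L\iota\gamma$. Then $\gamma'^2$ acts on $T/\lambda^m$ as $\gamma^2$ does. Hence almost all degree one primes of $F^+$ with Frobenius close to $\gamma'$ are very special inert and satisfy (P1)--(P5). Condition (P6) excludes only finitely many primes, since $(\O/\lambda^m)[\Sh]$ is finite. By Chebotarev's theorem, $e\bar s(\gamma'^2)=0$.

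For $g\in\Gamma_L$, compare $\gamma'=g\gamma$ with $\gamma$, and $\gamma'=g\iota\gamma$ with $\iota\gamma$. This gives
\[
e\bar s(g)+e\bar s(\gamma g\gamma^{-1})=0,\qquad e\bar s(g)-e\bar s(\gamma g\gamma^{-1})=0 .
\]
So $e\bar s(\Gamma_L)=0$. But $\bar s(\Gamma_L)$ spans $\bar T$, by \eqref{sah} and irreducibility.
\end{proof}

\section{Tame families}\label{S5}
\subsection{Families and enlargements}
Let $\Lambda=\O[[t_1,\dots,t_g]]$, where $g\ge0$, and put $\Lambda_n=\Lambda/\m_\Lambda^n$.

\begin{definition}
A \emph{family} over $\Lambda$ is a sequence of twists $(\Lambda_n,\chi_n,Q_n)$, $n\ge1$, with $\chi_n=\prod_i(1+t_i)^{\psi_{i,n}}$. Here the $\psi_{i,n}\colon\Gamma_F\to\Z/\ell^n$ are anticyclotomic and unramified outside $Q_n$. We require $Q_n$ to consist of neutral places and a bounded number of \emph{marked} places, which satisfy $q_v\equiv1\bmod\ell^n$.
\end{definition}

We may pass to a subsequence and reduce its $n$-th term to $\Lambda_n$. We call this \emph{extraction}. The rings $\Lambda_n$ are finite, and the sizes $d$ in Lemma \ref{complex} are bounded. After extraction we may therefore assume, and always do, that the matrices of Lemma \ref{complex} and the periods $\theta_{Q_n}(\chi_n)$ are the reductions of fixed elements
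\[
\Phi\in M_d(\Lambda),\qquad\theta\in\Lambda .
\]
Put $\Delta=\det\Phi$. In the same way, we treat any further sequence of elements of $\Lambda_n$ as an element of $\Lambda$. Further extraction does not change the limits already taken.

An \emph{enlargement} of a family adds variables, with their characters, and adds only neutral places to $Q_n$. By Lemma \ref{complex} and \eqref{ev}, setting the new variables to zero gives back $\Phi$, in suitable bases, and a unit times $\theta$.

\begin{definition}
A family is \emph{prepared} if the following hold.
\begin{enumerate}
\item[(a)] Some ideal $\mathfrak b\subseteq\Lambda$, contained in no prime of height one, kills $H^1(F_w,T_M)$ for all $n$, all $w\mid Q_n$ and all finite $\Lambda_n$-modules $M$.
\item[(b)] There are two variables $t$ such that, for every $n$, $\chi_n$ takes the value $1+t$ on an inertia element above $Q_n$.
\end{enumerate}
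\end{definition}

\begin{lemma}\label{prep}
Every family has a prepared enlargement. An enlargement of a prepared family by characters that are locally trivial above $Q_n$ is prepared.
\end{lemma}
\begin{proof}
At a neutral place all local cohomology vanishes. This gives the second assertion, and shows that only marked places matter in (a).

By Lemma \ref{chars}(2), add a variable $x$ whose character is unramified at the marked places, with value $\pm1$ on Frobenius. Add also a variable $y$ whose character is totally ramified there. For $w$ above a marked place, let $1+b_w$ be the value of $\chi_n$ on a generator of tame inertia, and let $P_w=\det(1-\Fr_w|T_{\Lambda_n})$ for some Frobenius lift. Both outer terms of the inflation--restriction sequence for $H^1(F_w,T_M)$ are killed by $b_w$ and $P_w$. The element $b_w$ has no constant term and its coefficient of $y$ is a unit, so it is prime. When all variables except $x$ are set to zero, $b_w$ vanishes and $P_w$ does not. So $b_w\nmid P_w$, and we can take $\mathfrak b=\prod_w(b_w,P_w)^2$.

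For (b), add two more variables by Lemma \ref{chars}(1), using two new places with Frobenius close to $\iota$.
\end{proof}

\subsection{Heights and divisibility}
The \emph{corank} of $\Phi$ at a prime is the dimension of its cokernel over the residue field. For a ring $D$ we write $D[\varepsilon]$ for the dual numbers.

\begin{proposition}\label{height}
Consider a prepared family and a prime $\fP\subset\Lambda$ of height one at which $\Phi$ has corank at least $3$. Put $D=\Lambda/\fP$. There is an enlargement by two variables $z_1,z_2$, with characters locally trivial above $Q_n$, whose matrix $\Phi'$ has the following property. For every nonzero $(c_1,c_2)\in D^2$, the cokernel of $\Phi'$ over $\mathrm{Frac}(D)[\varepsilon]$, under $z_i\mapsto c_i\varepsilon$, is not free.
\end{proposition}
\begin{proof}
Choose linearly independent $x_1,x_2,x_3\in\mathfrak b\cdot\ker(\Phi|D^d)$. Let $\alpha\ne0$ be a $3\times3$ minor of the matrix with these columns. One of the two variables in (b), say $t$, is nonzero in $D$.

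Fix $n$, and put $D_n=D\otimes_\Lambda\Lambda_n$ and $N=T_{D_n}$. The $x_i$ define classes in $H^1(C_{Q_n}(D_n))$ which are locally trivial above $Q_n$. Their cocycles factor through $\Gal(\Omega/F)$. Since $\iota$ acts as $-1$, we can represent them by cocycles $s_i$ with $s_i(\iota)=0$. Put $s_i^c(g)=s_i(g^c)$. This is a cocycle in $N^c$, and $s_i^c(\iota)=0$ since $\iota^c=\iota$. Let $L$ be the extension of $F(\mu_{\ell^n})$ cut out by $N\oplus N^c$. The six cocycles restrict to a homomorphism $\mathbf s\colon\Gamma_L\to N^3\oplus(N^c)^3$.

\emph{Step 1: the $D_n$-span $Y$ of $\mathbf s(\Gamma_L)$ contains $t\alpha(N^3\oplus(N^c)^3)$.} The module $Y$ is $\Gamma_F$-stable. The map $D_n[\Gamma_F]\to\End_{D_n}(N)$ is onto, by Burnside's theorem and Nakayama's lemma. So the projection of $Y$ to $N^3$ is $T\otimes Y_0$ for a submodule $Y_0\subseteq D_n^3$. The class of $(s_1,s_2,s_3)$ with coefficients in $D_n^3/Y_0$ vanishes on $\Gamma_L$, and hence is zero by \eqref{sah}. By Lemma \ref{complex}(1), the rows of the matrix $(x_1,x_2,x_3)$ then lie in $Y_0$. Thus $Y_0\supseteq\alpha D_n^3$. Since $c$ normalizes $\Gamma_L$, the projection to $(N^c)^3$ is the same module. Finally, the inertia element in (b) acts as $1+t$ on $N$ and as $(1+t)^{-1}$ on $N^c$. Their difference is a unit times $t$, so $Y$ contains $t$ times each projection.

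\emph{Step 2: the heights.} We have a pairing $\langle\,,\rangle\colon N\times N^c\to D_n(1)$. For $j=2,3$, the class $s_1\cup s_j^c$ is locally trivial everywhere. It therefore vanishes, by the Hasse principle for the Brauer group. Choose cochains $\beta_j\colon\Gamma_F\to D_n(1)$ with $d\beta_j=s_1\cup s_j^c$, and trivialize $D_n(1)$ as a module by a primitive $\ell^n$-th root of unity $\zeta$. On $\Gamma_L$,
\[
\beta_j(gg')=\beta_j(g)+\beta_j(g')-\langle s_1(g),s_j^c(g')\rangle .
\]
Thus $(s_1,s_j^c,\beta_j)$ restricts to a homomorphism from $\Gamma_L$ to an $\ell$-group, and $\beta_j$ factors through $\Gal(\Omega/F)$. Also $\beta_j(\iota)=0$, because $\iota^2=1$ and $s_1(\iota)=0$.

For $g,g'\in\Gamma_L$, put $\sigma=\iota[g,g']$. All six cocycles vanish at $\sigma$ and at $\sigma^c$. The quantity $h_j(g,g')=\beta_j(\sigma)+\beta_j(\sigma^c)$ equals
\[
\langle s_1(g'),s_j^c(g)\rangle-\langle s_1(g),s_j^c(g')\rangle+\langle s_1^c(g'),s_j(g)\rangle-\langle s_1^c(g),s_j(g')\rangle ,
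\]
where all values are viewed in the underlying module $T\otimes D_n$. So $h=(h_2,h_3)$ is a $D_n$-bilinear function of $\mathbf s(g)$ and $\mathbf s(g')$. Evaluate this bilinear function on a vector with only an $s_1$-component and a vector with only an $s_j^c$-component. By Step 1, the span of the vectors $h(g,g')$ contains $(t\alpha)^2D_n^2$. Hence $(t\alpha)^4$ lies in the ideal generated by the determinants of pairs of such vectors.

Fix $n_0$ with $(t\alpha)^4\ne0$ in $D_{n_0}$. For each $n\ge n_0$, we can choose two pairs $(g,g')$ whose vectors $h^{(1)},h^{(2)}$ have determinant nonzero in $D_{n_0}$. Let $\sigma_1,\sigma_2$ be the corresponding elements $\sigma$.

\emph{Step 3: the enlargement.} Take $S$ containing $\Sigma$ and the places above $Q_n$, so large that all our cochains factor through $\Gamma_{F,S}$. They factor through a finite Galois extension of $F^+$ in $\Omega$, unramified outside $S$ and containing $F_{S,n}$ and $L$. Choose places $w_1,w_2\notin S$, above distinct good split places, with Frobenius elements $\sigma_1,\sigma_2$ in that extension. They are neutral and split completely in $F_{S,n}$. Lemma \ref{chars}(1) gives characters $\psi_1,\psi_2$. We normalize $\psi_i$ to take the value $1$ on the tame generator at $w_i$ determined by $\zeta$. It then takes the value $1$ on the corresponding generator at $w_i^c$, because $c$ inverts both $\psi_i$ and $\zeta$.

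Attach these characters to $z_1,z_2$ and extract. The vectors $h^{(1)},h^{(2)}$ converge to linearly independent vectors of $D^2$.

\emph{Step 4: the obstruction.} Suppose that the cokernel is free for some $(c_1,c_2)$. Then every vector in the kernel modulo $\varepsilon$ lifts to the kernel. So for some nonzero $a\in D$, the vector $ax_1$ lifts to $\ker(\Phi'|D[\varepsilon]^d)$. We work at stage $n$ with coefficients in $D_{n-1}[\varepsilon]$, which is a module over the $n$-th ring of the enlarged family. We get a Selmer cocycle $as_1+\varepsilon s'$. With $\Psi=c_1\psi_1+c_2\psi_2$, the cocycle relation reads $ds'=-a\Psi\cup s_1$. Therefore
\[
s'\cup s_j^c-a\Psi\cup\beta_j
\]
is a $2$-cocycle with values in $D_{n-1}(1)$. We compute its local invariants.
\begin{itemize}
\item On $S$ we have $\Psi=0$. Above $Q_n$ the class of $s_j^c$ is trivial. At the other places of $S$, both $s'$ and $s_j^c$ lie in $Z^1_f$. The invariant is zero.
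\item Outside $S$ and the $w_i,w_i^c$, the cocycle is inflated from the unramified quotient. The invariant is zero.
\item At $w_i$ and $w_i^c$, the cocycle $s_j^c$ vanishes identically on the decomposition group, and $\beta_j$ is an unramified homomorphism. Up to a universal sign, the invariants are $ac_i\beta_j(\sigma_i)$ and $ac_i\beta_j(\sigma_i^c)$.
\end{itemize}
The invariants sum to zero. Letting $n\to\infty$ gives $a(c_1h^{(1)}+c_2h^{(2)})=0$ in $D^2$, and so $c_1=c_2=0$.
\end{proof}

\begin{theorem}\label{div}
In every family, $\Delta$ divides $\theta^2$.
\end{theorem}
\begin{proof}
It suffices to prove this for an enlargement, so we assume that the family is prepared. Let $X$ be the cokernel of the transpose of $\Phi$. For a finite $\Lambda_n$-module $M$ we have $\Hom(X,M)=H^1(C_{Q_n}(M))$. By Proposition \ref{ann}, $\mathfrak b\theta$ kills all these groups, and so it kills $X$. If $\Delta=0$, it follows that $\theta=0$. Assume that $\Delta\ne0$.

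Let $e$ be the largest corank of $\Phi$ at a prime of height one, and suppose that $e\ge3$. Apply Proposition \ref{height} to each of the finitely many such primes of corank $e$, and add all the resulting variables $\mathbf z$. We get a prepared family over a ring $\Lambda'$, with matrix $\Phi'$. We claim that $\Phi'$ has corank less than $e$ at every prime of height one.

Let $\pi$ be a prime factor of $\det\Phi'$. Then $\pi|_{\mathbf z=0}$ is a nonunit dividing $\Delta$, so $\pi\in(\fP,\mathbf z)$ for some prime $\fP\subset\Lambda$ of height one. The corank at $(\pi)$ is at most the corank at $\fP$. Suppose that both equal $e$. Over the localization at $(\fP,\mathbf z)$, the matrix $\Phi'$ is then equivalent to the direct sum of an identity matrix and an $e\times e$ matrix divisible by $\pi$. Send the two variables attached to $\fP$ to $c_1\varepsilon,c_2\varepsilon$, and the other new variables to zero. The vanishing of $\pi$ in $(\Lambda/\fP)[\varepsilon]$ is one linear condition on $(c_1,c_2)$, so it has a nonzero solution. For this solution the cokernel of $\Phi'$ is free, contrary to Proposition \ref{height}. This proves the claim.

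Repeating the process, we may assume that $e\le2$. At each prime $\fP$ of height one, $X_\fP$ is now generated by two elements and killed by $\theta$. So $\ord_\fP\Delta\le2\ord_\fP\theta$. Since $\Lambda$ is factorial, the theorem follows.
\end{proof}

\subsection{Independence of the family}
\begin{theorem}\label{rigid}
There is $\mu\in\Z_{\ge0}\cup\{\infty\}$ such that, in every family with $\Delta\ne0$, the constant term of $\theta^2/\Delta$ has valuation $\mu$.
\end{theorem}
\begin{proof}
Given two such families, form a third by taking the variables of both and the union of their sets $Q_n$. Enlarge it by a variable $x$ as in the proof of Lemma \ref{prep}. By Theorem \ref{div}, its period and determinant satisfy $\theta''^2=U\Delta''$ for some power series $U$.

Set the variables of the second family to zero. We obtain the first family enlarged by $x$, with period $\theta(x)$ and determinant $\Delta(x)$, except that $Q_n$ contains extra places at which $\chi_n$ is unramified. Let $P$ be the product of the $P_v$ over the extra marked places. It is nonzero because of the variable $x$. By \eqref{ev} and Lemma \ref{complex}(3), $\theta''$ and $\Delta''$ specialize to unit multiples of $P\theta(x)$ and $P^2\Delta(x)$. Cancel $P^2$ and set $x=0$. We find that $\theta^2/\Delta$ is a unit times a specialization of $U$. So its constant term has valuation $\ord_\lambda U(0)$. The same holds for the second family.
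\end{proof}

\section{Proof of the main theorems}\label{S6}
\subsection{The upper bound}
\begin{proof}[Proof of Theorem \ref{A}]
Take the family with $\Lambda=\O$ and $Q_n=\emptyset$, so that $\theta=\mathcal P(f)$. In the direct limit over the modules $\O/\lambda^n$, our local conditions become those of Bloch and Kato. Above $\ell$ this was recalled after \eqref{FL}. Elsewhere both are zero, by purity and Lemma \ref{minimal}. Since $H^1(C_\emptyset(M))$ is left exact in $M$,
\[
\Sel(F,T)[\lambda^n]=H^1(C_\emptyset(\O/\lambda^n))=\ker(\Phi|(\O/\lambda^n)^d).
\]
Thus $\len\Sel(F,T)=\ord_\lambda\Delta$, and Theorem \ref{div} applies.
\end{proof}

\subsection{Transverse Selmer groups}
From now on we assume (L8).

\begin{lemma}\label{sympl}
The representation $T$ has two extensions $T^\pm$ to $\Gamma_{F^+}$. Each carries a perfect alternating pairing with values in $\O(1)$.
\end{lemma}
\begin{proof}
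Write $\rho$ for the action on $T$, and take $\gamma$ as in the proof of Proposition \ref{ann}. By \eqref{sd}, there is $J\in\mathrm{GL}(T)$ with $J\rho(g)J^{-1}=\rho(\gamma g\gamma^{-1})$. It preserves the line fixed by $\gamma^2$, and we scale it to act there by $\pm1$. Then $J^2=\rho(\gamma^2)$ by Schur's lemma. This gives the two extensions.

The self-duality $[\,,]$ of \eqref{sd} is symmetric or alternating. It cannot be symmetric, because $\tau$ would then be an orthogonal transformation of determinant $1$ with $\tau-1$ of odd rank. The pairing $[x,cy]$ is a multiple of $\langle x,y\rangle$, and so it is symmetric. Hence $[cx,cy]=-[x,y]$, as required.
\end{proof}

Let $R=\O/\lambda^m$. Let $v$ be a Kolyvagin place of level $n\ge m$, equipped with a totally ramified $\psi\colon\Gamma_{F_w}\to\Z/\ell^n$. Define $H^1_\tr\subseteq H^1(F_w,T_R)$ to be the kernel of cup product with $\psi$. Cup product with $\psi$ identifies $H^0$ with $H^1/H^1_\unr$ and, dually, $H^1_\unr$ with $H^2$. Also $\psi\cup\psi=0$. It follows that $H^1_\tr=\psi\cup H^0$, and that
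\[
H^1(F_w,T_R)=H^1_\unr\oplus H^1_\tr
\]
is a sum of two isotropic free $R$-modules of rank one, for a perfect symmetric pairing.

For a finite set $B$ of such places, let $\Sel_B(R)$ be the Selmer group of $T_R$ with the condition $H^1_\tr$ (or its conjugate) above $B$ and $H^1_f$ elsewhere. It is the direct sum of Selmer groups $\Sel_B^\pm(R)$ for $T^\pm$ over $F^+$, with self-dual local conditions. For $j\le m$, its $\lambda^j$-torsion is $\Sel_B(\O/\lambda^j)$. Indeed, the conditions $H^1_f$ are compatible with $\O/\lambda^j\hookrightarrow R$ by the proof of Lemma \ref{complex}, and so are the transverse ones, because this inclusion is injective on the local $H^2$. The following argument is modelled on Howard \cite[\S2.2]{How}.

\begin{proposition}\label{transverse}
Let $\nu\ge0$, and let $B$ range over sets of $\nu$ Kolyvagin places of level $n$.
\begin{enumerate}
\item We have $\len\Sel_B^\pm(R)\ge\sum_{i>\nu}\min(e_i^\pm,m)$.
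\item If $\nu\not\equiv\varrho^\pm\bmod2$, then $\len\Sel_B^\pm(R)\ge m$.
\item If $\nu\equiv\varrho^+\equiv\varrho^-\bmod2$, then some $B$ gives equality in \textup{(1)} for both signs.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (1) holds because $\Sel^\pm_B(R)$ contains the kernel of a map $\Sel_\emptyset^\pm(R)\to R^\nu$. For the rest we make three observations, valid for any set $B$.

(i) Let $v\notin B$, and let $\mathcal L\subseteq H^1_\unr\oplus H^1_\tr=R^2$ be the image of the Selmer group of $T^\pm_R$ relaxed at $v$. By global duality, $\mathcal L=\mathcal L^\perp$. If $(a,b),(a',b')\in\mathcal L$, then $ab=a'b'=ab'+a'b=0$. One of $a,a'$ divides the other, so $ab'=0$. Thus $(a,0)\in\mathcal L$, and $\mathcal L=\lambda^{m-e}R\oplus\lambda^eR$ for some $e$. So $\loc_v\Sel^\pm_B(R)$ has length $e$, and $\Sel^\pm_{B\cup\{v\}}(R)$ contains the kernel of $\loc_v$ on $\Sel_B^\pm(R)$ with colength $m-e$. In particular, the dimension of $\Sel^\pm_B(k)$ drops by one if $\loc_v$ is nonzero on it, and grows by one otherwise.

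(ii) Given $s^\pm\in\Sel^\pm_B(R)$, there is a Kolyvagin place $v\notin B$ of level $n$ such that $\loc_v$ is injective on $Rs^+$ and on $Rs^-$. It is enough to treat at most two nonzero classes $\bar s\in H^1(F,\bar T)$. Let $L$ be the extension of $F(\mu_{\ell^n})$ cut out by $T/\lambda^n$. By \eqref{sah}, the function $g\mapsto\bar s(g\tau)$ from $\Gamma_L$ to $\bar T/(\tau-1)\bar T$ is a constant plus a nonzero homomorphism. It vanishes on a set of measure at most $1/\ell<1/2$. So some $g$ avoids both zero sets, and we take $\Fr_w$ close to $g\tau$.

(iii) We have $\Sel^\pm_B(R)\simeq R^\epsilon\oplus M\oplus M$ for some $M$, where $\epsilon\in\{0,1\}$ and $\epsilon\equiv\varrho^\pm+\#B\bmod 2$. To see this, fix the sign. By (i) and (ii), there is a set $B'$ of $\dim\Sel_B^\pm(k)$ further places with $\Sel^\pm_{B\cup B'}(R)=0$. The Selmer group relaxed at $B'$ then embeds as a Lagrangian of $\bigoplus_{B'}(H^1_\unr\oplus H^1_\tr)$ which meets $\bigoplus H^1_\tr$ trivially. So it is the graph of an alternating matrix of size $\#B'$, and $\Sel^\pm_B(R)$ is the kernel of that matrix. This gives the decomposition, with $\epsilon\equiv\dim\Sel^\pm_B(k)$. For $B=\emptyset$ and $m$ large, it shows that $\dim\Sel_\emptyset^\pm(k)\equiv\varrho^\pm$. The parity for general $B$ follows from (i).

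Part (2) follows from (iii). For (3), add places one at a time, using (ii) for elements $s^\pm$ of maximal order. Let $(a_1\ge a_2\ge\cdots)$ be the lengths of the cyclic factors of the current group, for one sign. The kernel of $\loc_v$ has type $(a_2,a_3,\dots)$, and it has colength $m-a_1$ in the new group. If $a_1=m$, the new type is $(a_2,a_3,\dots)$. If $a_1<m$, then $\epsilon=0$ and $a_1=a_2$. The new group then has a free summand by (iii), so comparing lengths shows that its type is $(m,a_3,a_4,\dots)$. In this case the number of remaining steps was even, and the next step gives $(a_3,a_4,\dots)$. After $\nu$ steps, exactly the $\nu$ largest factors have been removed.
\end{proof}

\subsection{Derived periods}
Take a sequence of data of order $\nu$ and level $n=1,2,\dots$. Let $B_n$ be their sets of Kolyvagin places, equipped with the local components of $\psi=\psi_1+\dots+\psi_\nu$, and let $\delta_n$ be their derived periods.

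\begin{proposition}\label{leading}
After extraction, the $\delta_n$ converge to some $\delta\in\O$, and
\[
2\ord_\lambda\delta=\mu+\lim_{n\to\infty}\len\Sel_{B_n}(\O/\lambda^{n-1}).
\]
\end{proposition}
\begin{proof}
Consider the family $\chi_n=(1+y)^\psi$ over $\Lambda=\O[[y]]$, with marked places $B_n$. Its period is the specialization at $y_1=\dots=y_\nu=y$ of the period for $\prod_i(1+y_i)^{\psi_i}$. By \eqref{ev}, the latter vanishes when any $y_i$ is set to zero, because $\det(1-\Fr_w|T)\equiv0\bmod\lambda^n$ at $v_i$. So all its monomials are divisible by $y_1\cdots y_\nu$. The coefficient of $y_1\cdots y_\nu$ is the derived period. Hence
\[
\theta\equiv\delta y^\nu\bmod y^{\nu+1}.
\]

For $w\mid B_n$ we have $H^2(F_w,T_{\Lambda_n})\simeq\Lambda_n/y$. By Lemma \ref{complex}(2) and extraction, we obtain a surjection $\coker\Phi\to(\Lambda/y)^{2\nu}$. Choose the basis of the target of $\Phi$ so that this surjection is given by the first $2\nu$ coordinates. The first $2\nu$ rows of $\Phi$ are then divisible by $y$. Dividing them by $y$ gives a matrix $\Phi^\tr$ with $\Delta=y^{2\nu}\det\Phi^\tr$.

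Let $R=\O/\lambda^{n-1}$. A vector $s\in R^d$ lies in $H^1(C_{Q_n}(R))$ exactly when the last $d-2\nu$ coordinates of $\Phi^\tr(0)s$ vanish. In that case, the first $2\nu$ coordinates are the local components of the image of $s$ under the connecting map of $0\to R\to R[y]/y^2\to R\to0$. Up to sign, these are the classes $\psi\cup\loc_ws$. Therefore
\[
\ker(\Phi^\tr(0)|R^d)=\Sel_{B_n}(R),
\]
and the limit in the statement is $\ord_\lambda\det\Phi^\tr(0)$. If $\Delta\neq0$, compare the coefficients of $y^{2\nu}$ in $\theta^2=(\theta^2/\Delta)\Delta$ and use Theorem \ref{rigid}. If $\Delta=0$, then $\theta=0$ by Theorem \ref{div}, and both sides are infinite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}\textup{(1)} and \textup{(2)}]
First apply Proposition \ref{leading} to data minimizing $\ord_\lambda\delta_n$, so that $\ord_\lambda\delta=\partial^{(\nu)}$. By Proposition \ref{transverse}(2), $\partial^{(\nu)}=\infty$ unless $\nu\equiv\varrho^+\equiv\varrho^-\bmod2$. Since $\partial^{(\infty)}<\infty$, this proves (1). By Proposition \ref{transverse}(1),
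\[
2\partial^{(\nu)}\ge\mu+\sum_{i>\nu}(e_i^++e_i^-).
\]
Now let $\nu\equiv\varrho^\pm$. Take the sets given by Proposition \ref{transverse}(3) with $m=n$, and complete them to data by Lemma \ref{chars}(2). Proposition \ref{leading} then gives the reverse inequality. The sum is zero for large $\nu$, so $\mu=2\partial^{(\infty)}$. This proves (2).
\end{proof}

\subsection{The exterior square}
Let $\mathsf R$ be the ring classifying the deformations $\rho$ of $\bar T$ with $\rho^c\simeq\rho^*(1)$ which are unramified outside $\Sigma$ and Fontaine--Laffaille above $\ell$. Let $\mathsf M$ be the localization of $\O[\Sh]$ at the maximal ideal attached to $\Pi$ in the Hecke algebra away from $\Sigma$. Conditions (L1), (L2) and (L5) allow us to apply \cite[Theorem 3.6.3]{LTXZZ2} to the definite space $V$. It says that $\mathsf R$ is the Hecke algebra acting on $\mathsf M$, that $\mathsf R$ is a complete intersection, and that $\mathsf M$ is free over $\mathsf R$. In particular, $\mathsf R$ is reduced, and finite and flat over $\O$.

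\begin{proof}[Proof of Theorem \ref{B}\textup{(3)}]
The operation $\rho\mapsto\rho^*(1)$ defines an involution of $\mathsf R$. Let $I$ be the ideal generated by the odd elements. The kernel $\mathfrak a$ of the point $\mathsf R\to\O$ given by $T$ is stable under the involution, and $\mathfrak a/\mathfrak a^2$ is finite. Let $b$ be the length of its odd part.

An element of $\Hom(\mathfrak a/\mathfrak a^2,E_\lambda/\O)$ is a first order deformation of $T$. It is given by a class $x\in H^1(F,\End(T)\otimes E_\lambda/\O)$ which satisfies the local conditions and $cx=-x^\dagger$. Here $\dagger$ is the adjoint for the alternating form, and $c$ acts through $T^+$. The involution sends $x$ to $-x^\dagger$. So the odd classes are those with values in the self-adjoint endomorphisms, which form $(\wedge^2T)(-1)$, and with $cx=-x$. Bloch--Kato classes satisfy the local conditions, since above $\ell$ they come from crystalline self-extensions of $T$. Hence
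\[
b\ge\len\Sel\bigl(F^+,(\wedge^2T^+)(-1)\otimes\eta\bigr).
\]

Write $\mathsf R=\O[[X_1,\dots,X_s]]/(g_1,\dots,g_s)$ with $\mathfrak a=(X_1,\dots,X_s)$, and write $g_i=\sum_ja_{ij}X_j$. As $\ell$ is odd, we may take every $X_j$, $g_i$ and $a_{ij}$ to be even or odd, with compatible parities. By Tate's lemma \cite[Proposition 2.1]{dSRS}, the annihilator of $\mathfrak a$ is generated by $\det(a_{ij})$. Modulo $I$ the matrix $(a_{ij})$ is block diagonal, with blocks $a^+$ and $a^-$ for the even and the odd variables. The constant matrices $a^\pm(0)$ present the even and odd parts of $\mathfrak a/\mathfrak a^2$. So both blocks are square, and $\ord_\lambda\det a^-(0)=b$. By Cramer's rule, $\det a^+$ kills the image of $\mathfrak a$ in $\mathsf R/I$. Therefore
\[
\det(a_{ij})\equiv\det a^+\cdot\det a^-\equiv\det a^+\cdot\det a^-(0)\pmod I .
\]
Since $\mathsf M$ is free and $\mathfrak af=0$, we conclude that $f=\lambda^bf_1+f_2$ with $f_1\in\mathsf M$ and $f_2\in I\mathsf M$.

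The ideal $I$ kills every eigenform with self-dual Galois representation. So over $\overline\Q_\ell$, the form $f_2$ is a sum of eigenforms which are not self-dual. The argument of \S\ref{selfdual}, applied to these eigenforms, shows that all their twisted periods vanish. Hence the twisted periods of $f_2$ vanish in every group ring $\O[\cG]$. A derived period is the value of an $\O$-linear map on such a group ring element. Thus all derived periods of $f$ are divisible by $\lambda^b$, and $\partial^{(\infty)}\ge b$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
We have $\partial^{(0)}=\ord_\lambda\mathcal P(f)<\infty$, so $\varrho^\pm$ is even by Theorem \ref{B}(1). Since $\Sel(F,T)=\Sel(F^+,T^+)\oplus\Sel(F^+,T^-)$, the equality is Theorem \ref{B}(2) for $\nu=0$. The inequality follows from Theorem \ref{B}(3).
\end{proof}

\begin{thebibliography}{LTXZZ2}
\bibitem[BC]{BC} J. Bella\"iche and G. Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compos. Math. 147 (2011).
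\bibitem[BD]{BD} M. Bertolini and H. Darmon, \emph{Iwasawa's main conjecture for elliptic curves over anticyclotomic $\Z_p$-extensions}, Ann. of Math. 162 (2005).
\bibitem[BK]{BK} S. Bloch and K. Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, 1990.
\bibitem[CZ]{CZ} M. Corato-Zanarella, \emph{First explicit reciprocity law for unitary Friedberg--Jacquet periods}, arXiv:2602.09831.
\bibitem[dSRS]{dSRS} B. de Smit, K. Rubin and R. Schoof, \emph{Criteria for complete intersections}, in Modular Forms and Fermat's Last Theorem, Springer, 1997.
\bibitem[GS]{GS} A. Graham and S. W. A. Shah, \emph{Anticyclotomic Euler systems for unitary groups}, arXiv:2001.07825.
\bibitem[HIT]{HIT} \emph{Horizontal Iwasawa theory and applications}, arXiv:2612.08228.
\bibitem[How]{How} B. Howard, \emph{Bipartite Euler systems}, J. Reine Angew. Math. 597 (2006).
\bibitem[Kim]{Kim} C.-H. Kim, \emph{A higher Gross--Zagier formula and the structure of Selmer groups}, arXiv:2203.12161.
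\bibitem[Kol]{Kol} V. Kolyvagin, \emph{On the structure of Selmer groups}, Math. Ann. 291 (1991).
\bibitem[KN]{KN} D. Kriz and A. C. Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, preprint, 2023.
\bibitem[Kur]{Kur} M. Kurihara, \emph{The structure of Selmer groups of elliptic curves and modular symbols}, arXiv:1407.2465.
\bibitem[LTX]{LTX} Y. Liu, Y. Tian and L. Xiao, \emph{Iwasawa's main conjecture for Rankin--Selberg motives in the anticyclotomic case}, arXiv:2406.00624.
\bibitem[LTXZZ]{LTXZZ} Y. Liu, Y. Tian, L. Xiao, W. Zhang and X. Zhu, \emph{On the Beilinson--Bloch--Kato conjecture for Rankin--Selberg motives}, Invent. Math. 228 (2022).
\bibitem[LTXZZ2]{LTXZZ2} Y. Liu, Y. Tian, L. Xiao, W. Zhang and X. Zhu, \emph{Deformation of rigid conjugate self-dual Galois representations}, arXiv:2108.06998.
\bibitem[MR]{MR} B. Mazur and K. Rubin, \emph{Kolyvagin systems}, Mem. Amer. Math. Soc. 168 (2004).
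\bibitem[MT]{MT} B. Mazur and J. Tate, \emph{Refined conjectures of the ``Birch and Swinnerton-Dyer type''}, Duke Math. J. 54 (1987).
\bibitem[Nek]{Nek} J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).
\bibitem[Niz]{Niz} W. Nizio\l, \emph{Cohomology of crystalline representations}, Duke Math. J. 71 (1993).
\bibitem[Nor]{Nori} M. Nori, \emph{On subgroups of $\mathrm{GL}_n(\mathbb F_p)$}, Invent. Math. 88 (1987).
\bibitem[Pen]{Peng} H. Peng, \emph{On the Beilinson--Bloch--Kato conjecture for polarized motives}, arXiv:2509.18615.
\bibitem[Swe]{Swe} N. Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, preprint, 2020.
\bibitem[TU]{TU} J. Tilouine and E. Urban, \emph{Integral period relations and congruences}, Algebra Number Theory 16 (2022).
\end{thebibliography}

\end{document}
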